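\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bS}{\mathbb{S}}
\newcommand{\bF}{\mathbb{F}_p}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\aA}{\mathcal{A}}
\newcommand{\aE}{\mathcal{E}}
\newcommand{\aI}{\mathcal{I}}
\newcommand{\aJ}{\mathcal{J}}
\newcommand{\aU}{\mathcal{U}}
\newcommand{\sma}{\wedge}
\newcommand{\mm}{/\!\!/}
\newcommand{\bc}[1]{\langle #1\rangle}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\TS}{TS}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator*{\holim}{holim}

\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
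\newtheorem*{addm}{Addendum A}
\newtheorem*{mcor}{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{cons}[equation]{Construction}
\newtheorem{defn}[equation]{Definition}
\newtheorem*{ter}{Terminology}

\begin{document}

\title[Bousfield classes of commutative ring spectra]
{Bousfield classes of commutative ring spectra and a multiplicative Segal conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hovey asked which Bousfield classes are represented by $E_\infty$ ring
spectra. We show that no answer in terms of chromatic height is possible. At
every height these classes contain a copy of the power set of the natural
numbers, and their number is exactly the cardinality of the continuum. This
already happens among connective rings with $\pi_0=\bZ/p^2$. The proof rests on
a version of the Segal conjecture for commutative ring spectra. If $R$ is
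obtained from the sphere by coning off a map of Adams filtration at least two
from a connective finite spectrum, then for every finite $p$-group the proper
Tate construction on $R$ is given $p$-adically by the multiplicative tom Dieck
splitting of Blumberg and Mandell.
\end{abstract}

\maketitle

\section{Introduction}

Bousfield classes have organized stable homotopy theory for more than forty
years. They form a set \cite{Ohkawa}, but a complicated one: quotients of $BP$
by infinite regular sequences already represent uncountably many
\cite[\S2]{Ravenel}. A coherently commutative multiplication imposes strong
restrictions. A commutative ring spectrum in which $p=0$ is a wedge of
suspensions of $H\bF$ by a theorem of Steinberger \cite[III.4.1]{BMMS}. A
rationally trivial one is $K(n)$-acyclic for all finite $n$ by a theorem of
Mathew, Naumann, and Noel \cite{MNN-May}. More generally, Hahn \cite{Hahn}
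proved Hovey's conjecture that a $K(n)$-acyclic commutative ring spectrum is
$K(n+1)$-acyclic; see \cite{BSY} for a second proof. A nonzero $p$-local
commutative ring spectrum $R$ therefore has a \emph{height}, the supremum of
the finite $n$ with $K(n)_*R\neq0$, taken to be $-1$ if there are none.

These theorems bear on Hovey's problem of classifying the Bousfield classes of
commutative ring spectra \cite[Miscellaneous Problem~2]{Hovey}, but only on the
part visible to Morava $K$-theory. They leave two basic questions.
\begin{enumerate}
\item Is the Bousfield class of a commutative ring spectrum of finite height
determined by chromatic information? For instance, if $p$ is nilpotent in
$\pi_0R\neq0$, must $\bc{R}=\bc{H\bF}$?
\item How many Bousfield classes of commutative ring spectra are there?
\end{enumerate}
This paper answers both. We prove the following theorem in
Section~\ref{sec:bousfield}.

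\begin{main}\label{main:bousfield}
Let $p$ be a prime and $-1\leq n\leq\infty$. There are connective $p$-local
commutative ring spectra $R(\alpha)$ of height $n$, indexed by the subsets
$\alpha\subset\bN$, with the following properties.
\begin{enumerate}
\item $\bc{R(\beta)}\leq\bc{R(\alpha)}$ if and only if $\alpha\subset\beta$.
\item The class $\bc{MU\sma R(\alpha)}$ does not depend on $\alpha$.
\item $\bc{R(\alpha)}\not\leq\bc{MU}$ for every $\alpha$.
\end{enumerate}
When $n=-1$, every $R(\alpha)$ has $\pi_0=\bZ/p^2$.
\end{main}

So the relation $p=0$ allows one nonzero Bousfield class, while the relation
$p^2=0$ allows chains and antichains of the size of the continuum. To state the
matching upper bound, and for the rest of the paper, we use the following
language.

\begin{ter}
A \emph{test map} is a map $f\colon I\to\bS$ with $I$ a finite spectrum. A ring
spectrum $E$ \emph{kills} $f$ if the composite $I\to\bS\to E$ is null. We write
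$\bS\mm f$ for the universal commutative ring spectrum with a null homotopy of
$f$. A test map is \emph{admissible} if $I$ is connective and $f$ is the
composite of two maps that are each zero on mod $p$ homology.
\end{ter}

\begin{addm}
The Bousfield class of a ring spectrum depends only on the test maps that it
kills, and every commutative ring spectrum is Bousfield equivalent to a
countable smash product of rings $\bS\mm f$. At each height there are exactly
$2^{\aleph_0}$ Bousfield classes of $p$-local commutative ring spectra.
\end{addm}

These results determine the number of classes and rule out a classification by
chromatic invariants. They do not give a list of all the classes, and we do not
know whether the analogue of Theorem~\ref{main:bousfield}(i) holds for complex
orientable rings.

The difficulty in Theorem~\ref{main:bousfield} is to show that a commutative
ring spectrum fails to kill a test map. A null homotopy of $f$ brings with it
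null homotopies of all the extended powers of $f$, and these are what drive the
theorems quoted above. We control them by equivariant methods. For a finite
group $G$, let $\epsilon^*$ be the left derived functor from commutative ring
spectra to genuine commutative ring $G$-spectra given by the trivial action.
Blumberg and Mandell \cite[Theorem~A]{BM} prove the multiplicative tom Dieck
splitting
\begin{equation}\label{eq:tds}
\Phi^G\epsilon^*R\simeq R\otimes\coprod_{(K)}BW_GK.
\end{equation}
Here $\otimes$ is the tensor of a commutative ring spectrum with a space, the
union is over conjugacy classes of subgroups, and the canonical map
$R\to\Phi^G\epsilon^*R$ comes from the component $K=G$. The left side maps to
the \emph{proper Tate construction} $R^{\tau G}=\Phi^GF(EG_+,\epsilon^*R)$,
which depends only on the spectrum $R$. The latter is usually much smaller; for
example, it vanishes when $R$ is complex orientable and $G$ is not abelian. Our
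second theorem, proved in Section~\ref{sec:segal}, gives a large supply of
rings for which nothing is lost.

\begin{main}[Multiplicative Segal Conjecture]\label{main:segal}
Let $f$ be an admissible test map, let $R=\bS\mm f$, and let $G$ be a finite
$p$-group. Then the maps
\[
(\epsilon^*R)^G\longrightarrow F(BG_+,R)
\qquad\text{and}\qquad
R\otimes\coprod_{(K)}BW_GK\longrightarrow R^{\tau G}
\]
are $p$-adic equivalences.
\end{main}

The theorem applies to $\bS\mm p^2$. It fails for $\bS\mm p$, by Steinberger's
theorem. Collapsing $\coprod BW_GK$ to a point gives the consequence that we use.

\begin{mcor}
With $R$ and $G$ as in Theorem~\ref{main:segal}, the completion map
$R\to R^\wedge_p$ extends to a map of commutative ring spectra
$R^{\tau G}\to R^\wedge_p$.
\end{mcor}

The main idea comes from \cite{BM}. A symmetric power of a free orthogonal
spectrum is the quotient of a Thom spectrum by a free action, so its geometric
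$L$ fixed points break up according to the actions of $L$ on a finite set. A
set with $j$ elements has at least $j/|L|$ orbits, and so the $j$th symmetric
power of a connected spectrum has highly connected geometric fixed points. We
show that the same estimate holds on the $E_2$-term of the Adams spectral
sequence for the Tate construction. That $E_2$-term does not see attaching maps
of Adams filtration two, which allows us to pass from free rings to $\bS\mm f$.

For free rings, Theorem~\ref{main:segal} is close to the Segal conjecture for
equivariant classifying spaces \cite{Carlsson,LMM,MSZ}, which is one of our
inputs. The use of the Adams spectral sequence goes back to Lin and
Gunawardena, and we rely on the Singer construction as developed by Adams,
Gunawardena, and Miller \cite{AGM} and on Lannes' functors \cite{Lannes}. Recent
extensions of the Segal conjecture treat smash powers with the permutation
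action \cite{LNR,Nikolaus} and certain large spectra for which the answer has
the same form as for the sphere \cite{BurklundSubramanian,Subramanian}. They do
not apply to $\bS\mm f$. The counting argument in Addendum~A is a variant of
Ohkawa's, and the separation of Bousfield classes by infinite tensor products
is modeled on Dwyer and Palmieri \cite{DP}.

\subsection*{Technical conventions}
A ring spectrum is a monoid in the stable category. A commutative ring spectrum
is a commutative orthogonal ring spectrum, or equivalently an $E_\infty$ ring
spectrum. The relation $\bc{E'}\leq\bc{E}$ means that $E$-acyclic spectra are
$E'$-acyclic. We fix a prime $p$, write $H=H\bF$ and $\aA$ for the Steenrod
algebra, and take homology with mod $p$ coefficients, reduced for based spaces.
For $Z$ with an action of $\Gamma$, we put $H^*_\Gamma(Z)=H^*(Z_{h\Gamma})$. A
spectrum is $c$-connective if its homotopy groups vanish in degrees less than
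$c$. Fixed point and geometric fixed point functors are derived and refer to a
complete universe.

\section{Bousfield classes of ring spectra and Theorem~\ref{main:bousfield}}
\label{sec:bousfield}

In this section we deduce Theorem~\ref{main:bousfield} and its addendum from
the corollary to Theorem~\ref{main:segal}. We first express the Bousfield order
in terms of test maps. Note that if $E$ kills $f$, then it kills $f\sma g$ for
every test map $g$.

\begin{prop}\label{prop:criterion}
Let $E$ and $E'$ be ring spectra. Then $\bc{E'}\leq\bc{E}$ if and only if, for
every sequence $f_1,f_2,\dotsc$ of test maps killed by $E$, some
$f_1\sma\dotsb\sma f_k$ is killed by $E'$.
\end{prop}

\begin{proof}
Suppose that $\bc{E'}\leq\bc{E}$ and that $E$ kills each
$f_k\colon I_k\to\bS$. Let $Z$ be the telescope of the spectra
$DI_1\sma\dotsb\sma DI_k$ along the dual maps $Df_k\colon\bS\to DI_k$. Each
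$E\sma Df_k$ is null, so $E\sma Z\simeq*$, and hence $E'\sma Z\simeq*$. The
class $\bS\to E'\sma Z$ therefore vanishes at a finite stage, which says that
$E'$ kills some $f_1\sma\dotsb\sma f_k$.

Conversely, assume the condition and let $E\sma Z\simeq*$. Let $Z_0\to Z$ be a
map from a finite spectrum. By compactness, we can factor it successively
through maps of finite spectra $h_k\colon Z_{k-1}\to Z_k$ such that each
$Z_{k-1}\to E\sma Z_k$ is null. The adjoints $f_k\colon Z_{k-1}\sma DZ_k\to\bS$
are then killed by $E$, so $E'$ kills some $f_1\sma\dotsb\sma f_k$. The adjoint
of $h_k\dotsm h_1$ factors through this smash product by way of the
coevaluations $\bS\to DZ_i\sma Z_i$. It follows that $E'_*Z_0\to E'_*Z$ is zero.
Since $Z_0\to Z$ was arbitrary, $E'_*Z=0$.
\end{proof}

Call $R$ an \emph{admissible ring} if it is $\bS\mm f$ for an admissible $f$.
Such a ring is connective and of finite type, with $H_0R=\bF$; see
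Construction~\ref{cons:filtration}. Finite smash products of admissible rings
are admissible, since they correspond to wedges of test maps. We say that a
test map \emph{survives} in $R$ if $R^\wedge_p$ does not kill it. The next lemma
is the only place where Theorem~\ref{main:segal} is used.

\begin{lem}\label{lem:euler}
Let $R_1,\dotsc,R_r$ be admissible rings, and let $z_i$ be a test map that
survives in $R_i$. For every $N\geq0$ there is an admissible test map
$f\colon I\to\bS$ such that $MU$ kills $f$, the cells of $I$ have dimension
greater than $N$, and $z_i\sma f$ survives in $R_i$ for all $i$.
\end{lem}

\begin{proof}
Fix a nonabelian finite $p$-group $G$ with reduced regular representation
$\bar\rho$. For any spectrum $E$,
\[
E^{\tau G}\simeq\hocolim_m F(BG^{-m\bar\rho},E).
\]
When $E$ is a ring spectrum, the unit of $E^{\tau G}$ is represented at each
stage by the image in $E$ of the stable Euler class
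$a_m\colon BG^{-m\bar\rho}\to\Sigma^\infty_+BG\to\bS$.

We first claim that if $E$ is a ring spectrum with $E^{\tau G}\simeq*$, then $E$
kills a test map $g$ such that every $z_i\sma g$ survives in $R_i$. Choose $m$
so that $a_m$ is null in $E$. Write $\hat R_i=(R_i)^\wedge_p$. The map
$R_i^{\tau G}\to\hat R_i^{\tau G}$ is a mod $p$ equivalence, so the corollary to
Theorem~\ref{main:segal} gives a unital map $\hat R_i^{\tau G}\to\hat R_i$.
Hence $\hat R_i^{\tau G}$ does not kill $z_i$, and so $z_i\sma a_m$ is nonzero
in $\hat R_i$-cohomology. The $\hat R_i$-cohomology groups of finite spectra
are finitely generated $\bZ_p$-modules, so there are no $\lim^1$ terms, and
$z_i\sma a_m$ stays nonzero on a large enough skeleton of $BG^{-m\bar\rho}$.
Take $g$ to be the restriction of $a_m$ to a skeleton that works for all $i$.
This proves the claim.

The claim applies to $E=MU$ (compare \cite{MNN-defect}). Indeed, $G$ has an
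irreducible complex representation of dimension greater than one. Its
projective space $Z$ has no $G$ fixed points, and the projective bundle theorem
makes $F(EG_+,MU)$ a retract of $F((EG\times Z)_+,MU)$, whose geometric $G$
fixed points vanish. It follows that $E^{\tau G}\simeq*$ for every $MU$-module
$E$. By exactness, the claim also applies to each Postnikov section
$\tau_{\leq N'}\bS$.

Apply the claim to $MU$ to obtain $g\colon J\to\bS$. Then apply it to
$\tau_{\leq N'}\bS$ and the maps $z_i\sma g$. The resulting test map lifts to
$\tau_{>N'}\bS$, so it factors through a test map $h\colon J'\to\bS$ where the
cells of $J'$ have dimension greater than $N'$. Each $z_i\sma g\sma h$ then
survives in $R_i$. Put $f=g\sma h$. For $N'$ large, the cells of $J\sma J'$ have
dimension greater than $N$. Both $g$ and $h$ are zero on homology, so
$f=h\circ(g\sma1)$ is admissible.
\end{proof}

Given admissible test maps $f_k\colon I_k\to\bS$ for $k\geq0$ and a set $S$ of
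positive integers, we write
\[
R_S=\bS\mm f_0\sma\bigwedge_{k\in S}\bS\mm f_k.
\]
For $S$ finite we also write $f_S\colon I_S\to\bS$ for the smash product of the
$f_k$ with $k\in S$, so that $f_\emptyset$ is the identity of $\bS$.

\begin{prop}\label{prop:independent}
Let $f_0$ be admissible. There are admissible test maps $f_1,f_2,\dotsc$, killed
by $MU$ and with $1$-connective sources, such that $f_{S'}$ survives in $R_S$
whenever $S$ and $S'$ are finite and disjoint.
\end{prop}

\begin{proof}
The map $f_\emptyset$ survives in $R_\emptyset$ because $H_0R_\emptyset\neq0$.
Suppose that $f_1,\dotsc,f_{k-1}$ have been chosen so that the conclusion holds
for subsets of $\{1,\dotsc,k-1\}$. Choose $N\geq0$ at least as large as the
dimensions of the corresponding $I_{S'}$. Let $f_k$ be given by
Lemma~\ref{lem:euler} for this $N$ and the finitely many pairs $(R_S,f_{S'})$.

Then $f_{S'\cup\{k\}}$ survives in $R_S$ by construction. The cofiber of
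$\bS\to\bS\mm f_k$ is $(N+2)$-connective, so the fiber of
$(R_S)^\wedge_p\to(R_{S\cup\{k\}})^\wedge_p$ is $(N+1)$-connective. This map is
therefore injective on homotopy classes of maps out of $I_{S'}$, and $f_{S'}$
survives in $R_{S\cup\{k\}}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:bousfield} from Theorem~\ref{main:segal}]
We begin by choosing $f_0$ so that $\bS\mm f_0$ has height $n$. For $n=\infty$,
take the map from the zero spectrum. For $n=-1$, take $p^2\colon\bS\to\bS$; then
$\pi_0(\bS\mm f_0)=\bZ/p^2$, and the height is $-1$ by \cite{MNN-May}.

For $0\leq n<\infty$, choose a finite $p$-torsion spectrum $F$ of type $n+1$
with a $v_{n+1}$ self-map $v\colon\Sigma^dF\to F$, $d>0$ \cite{HS}. Let
$f_0\colon\Sigma^{2kd}F\sma DF\to\bS$ be adjoint to $v^{2k}$. For $k$ large,
$v^k$ is zero on homology and the source is connective, so $f_0$ is admissible.
For $m\leq n$, the source and its extended powers are $K(m)$-acyclic, so
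$K(m)_*(\bS\mm f_0)=K(m)_*$. On the other hand, $(\bS\mm f_0)\sma v^{2k}$ is
null, while $v$ is an isomorphism on $K(n+1)_*F\neq0$. Hence
$K(n+1)_*(\bS\mm f_0)=0$, and the height is $n$ by \cite{Hahn}.

Now take $f_1,f_2,\dotsc$ as in Proposition~\ref{prop:independent}. Partition
the positive integers into infinite sets $B_\infty,B_0,B_1,\dotsc$, and define
\[
R(\alpha)=(R_S)_{(p)},\qquad S=\bigcup_{i\in\alpha}B_i.
\]
These rings are connective and have the same $\pi_0$ as $R(\emptyset)$. Since
$MU$ kills every $f_k$ with $k\geq1$, there are ring maps
$R(\emptyset)\to R(\alpha)\to MU\sma R(\emptyset)$. This proves (ii), and shows
that $R(\alpha)$ has height $n$.

If $S'$ is finite and disjoint from $S$, then $R(\alpha)$ does not kill
$f_{S'}$. Otherwise, by compactness, so would $(R_{S''})_{(p)}$ for some finite
$S''\subset S$, contrary to Proposition~\ref{prop:independent}. Applying
Proposition~\ref{prop:criterion} to the sequence $(f_k)_{k\in B_\infty}$ proves
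(iii). If $i\in\alpha$ and $i\notin\beta$, then applying it to
$(f_k)_{k\in B_i}$ shows that $\bc{R(\beta)}\not\leq\bc{R(\alpha)}$. If
$\alpha\subset\beta$, there is a ring map $R(\alpha)\to R(\beta)$, and so
$\bc{R(\beta)}\leq\bc{R(\alpha)}$. This proves (i).
\end{proof}

\begin{proof}[Proof of Addendum~A]
The first statement follows from Proposition~\ref{prop:criterion}. There are
countably many test maps up to equivalence, so ring spectra represent at most
$2^{\aleph_0}$ classes, and Theorem~\ref{main:bousfield} attains this bound. If
$E$ is commutative, the smash product of the rings $\bS\mm f$ over the test maps
killed by $E$ admits a ring map to $E$. It therefore kills exactly the same test
maps as $E$.
\end{proof}

\section{Geometric fixed points of symmetric powers}
\label{sec:sym}

This section describes $\epsilon^*(\bS\mm f)$ by means of a filtration whose
quotients are symmetric powers. Throughout, $G$ is a finite $p$-group, and an
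orthogonal spectrum is regarded as a genuine $G$-spectrum by giving it the
trivial action and evaluating it on all representations.

Let $\aI(V,U)$ be the space of linear isometries, and let $\aJ(V,U)$ be the
Thom space of the orthogonal complement bundle over it. There is a canonical
homeomorphism
\begin{equation}\label{eq:untwist}
\aJ(V,U)\sma S^V\cong\aI(V,U)_+\sma S^U.
\end{equation}
Fix $N\geq1$. For a finite based CW complex $B$, the free orthogonal spectrum
$F_NB$ models $\Sigma^{-N}B$. Its symmetric power
$\Sym^jF_NB=(F_NB)^{\sma j}/\Sigma_j$ has $U$th space
\[
\aJ(V,U)\sma_{\Sigma_j}B^{\sma j},\qquad V=\bR^N\otimes\bR^j.
\]
This is a based version of the generalized orbit desuspension spectra of
\cite{BM}.

Let $L\leq G$ have Weyl group $W=N_GL/L$. For a homomorphism
$\sigma\colon L\to\Sigma_j$, let $L_\sigma\leq G\times\Sigma_j$ be its graph,
let $\Gamma_\sigma$ be the Weyl group of $L_\sigma$, and let $O_\sigma$ be the
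set of $L$-orbits in $\{1,\dotsc,j\}$. The group $\Gamma_\sigma$ maps to $W$ and
acts on $O_\sigma$, and
\begin{equation}\label{eq:orbits}
|O_\sigma|\geq j/|G|.
\end{equation}
The following is the form of the fixed point calculation in
\cite[\S VI.1]{BM} that we need.

\begin{prop}\label{prop:sectors}
There is an equivalence of Borel $W$-spectra, natural in $B$,
\[
\Phi^L\Sym^jF_NB\simeq\bigvee_{[\sigma]}
\bigl(W_+\sma(\Sigma^{-N}B)^{\sma O_\sigma}\bigr)_{h\Gamma_\sigma},
\]
where $[\sigma]$ runs over the $(N_GL\times\Sigma_j)$-orbits of homomorphisms
$L\to\Sigma_j$.
\end{prop}

\begin{proof}
For any orthogonal $G$-spectrum $X$, we have
$\Phi^LX\simeq\hocolim_U\Sigma^{-U^L}X(U)^L$, with $U$ running through a
complete universe $\aU$ \cite[V\S4]{MM}. Since $V$ is a faithful
$\Sigma_j$-representation, $\Sigma_j$ acts freely on $\aI(V,U)$. A point of
$\aJ(V,U)\sma B^{\sma j}$ other than the base point therefore has $L$ fixed
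image in the quotient exactly when it is fixed by some $L_\sigma$, and then
$\sigma$ is unique. It follows that
\[
\bigl(\aJ(V,U)\sma_{\Sigma_j}B^{\sma j}\bigr)^L\cong
\bigvee_{[\sigma]}W_+\sma_{\Gamma_\sigma}
\bigl(\aJ(V,U)^{L_\sigma}\sma B^{\sma O_\sigma}\bigr).
\]
The kernel of $\Gamma_\sigma\to W$ is the centralizer of $\sigma$ in $\Sigma_j$.
It acts freely away from the base point, so we may replace the orbits by
homotopy orbits. Taking fixed points in \eqref{eq:untwist} identifies
$\Sigma^{-U^L}\aJ(V,U)^{L_\sigma}$ with
$\aI(V,U)^{L_\sigma}_+\sma S^{-V^{L_\sigma}}$ as a Borel
$\Gamma_\sigma$-spectrum. Finally, $\aI(V,\aU)^{L_\sigma}$ is contractible and
$V^{L_\sigma}\cong\bR^N\otimes\bR^{O_\sigma}$.
\end{proof}

Call a $G$-spectrum $X$ \emph{$G$-complete} if $X^G\to X^{hG}$ is a $p$-adic
equivalence. This property satisfies two-out-of-three in cofiber sequences. For
a finite group $\Pi$, let $E_G\Pi$ be the universal space for the family of
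graph subgroups of $G\times\Pi$, and let $B_G\Pi=E_G\Pi/\Pi$. By Carlsson's
theorem \cite{Carlsson} and its extension in \cite{LMM,MSZ}, the $G$-spectrum
$\Sigma^\infty_+B_G\Pi$ is $G$-complete.

\begin{lem}\label{lem:layers}
If the cells of $B$ other than the base point have dimension at least $N$, then
$\Sym^jF_NB$ is $G$-complete.
\end{lem}

\begin{proof}
Filter $B^{\sma j}$ by the dimension of the product cells. The quotients are
finite wedges of spaces $\Sigma_{j+}\sma_\Pi S^{V\oplus V'}$, where $\Pi$ is the
stabilizer of a product cell and $V'$ is a representation of $\Pi$. By
\eqref{eq:untwist}, the corresponding orthogonal spectrum has $U$th space
$S^U\sma(\aI(V,U)_+\sma_\Pi S^{V'})$. Since $\aI(V,\aU)$ is a model of $E_G\Pi$,
this spectrum is equivalent to $\Sigma^\infty(E_G\Pi_+\sma_\Pi S^{V'})$. A
finite $\Pi$-CW structure on $S^{V'}$ builds it from finitely many suspensions
of spectra $\Sigma^\infty_+B_G\Pi'$ with $\Pi'\leq\Pi$.
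\end{proof}

\begin{cons}\label{cons:filtration}
Let $f\colon I\to\bS$ be admissible. For $N$ large, represent $f$ by a based
map $I_0\to S^N$, where $I_0$ is a finite complex whose cells other than the
base point have dimension at least $N$. Let $C_0$ be its mapping cone and let
$Y_0=\Sigma I_0$. Write $C=\Sigma^{-N}C_0$ and $Y=\Sigma^{-N}Y_0$, so that there
is a cofiber sequence $\bS\to C\to Y$ with $Y$ finite and $1$-connective. With
$\bP$ the free commutative ring functor and $CI_0$ the cone on $I_0$, the map
$F_NI_0\to F_NS^N\to\bS$ defines a cofibrant commutative ring spectrum
\[
R=\bS\sma_{\bP F_NI_0}\bP F_N(CI_0)
\]
that models $\bS\mm f$. By \cite[\S IV.1]{BM}, $X=\epsilon^*R$ is this same
orthogonal spectrum with the trivial action.

The usual word length filtration of a cell attachment is a sequence of Hurewicz
cofibrations $\bS=X_0\to X_1\to\dotsb$ with colimit $X$ and with
\[
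X_j/X_{j-1}\cong\Sym^jF_NY_0.
\]
The evident map $F_NC_0\to X_1$ and the multiplication give maps
$\Sym^jF_NC_0\to X_j$. Their composites with the projections to $X_j/X_{j-1}$
are induced by the collapse $C_0\to Y_0$.
\end{cons}

By Proposition~\ref{prop:sectors} and \eqref{eq:orbits}, every geometric fixed
point spectrum of $X_j/X_{j-1}$ is $j/|G|$-connective and of finite type. The
hypothesis on the Adams filtration of $f$ enters through the next result.

\begin{prop}\label{prop:split}
For $L\leq G$ and $j\geq0$, there is an isomorphism of modules over both $\aA$
and $H^*(BW)$,
\[
H^*_W\bigl(\Phi^L(X/X_j)\bigr)\cong
\bigoplus_{i>j}\ \bigoplus_{[\sigma\colon L\to\Sigma_i]}
H^*_{\Gamma_\sigma}(Y^{\sma O_\sigma}).
\]
\end{prop}

\begin{proof}
Write $f=g\circ h$ with $g$ and $h$ zero on homology. The extension of comodules
\[
0\to\bF\to H_*C\to H_*Y\to0
\]
is pulled back from the corresponding extension for $g$ along $H_*(\Sigma h)=0$,
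so it splits. Realize a comodule section by a map of $H$-modules
$s\colon H\sma Y\to H\sma C$. A map of $H$-modules between spectra of this form
induces a comodule map exactly when its base changes along the two unit maps
$H\to H\sma H$ are homotopic, because both base changes are maps out of a free
$(H\sma H)$-module and are determined by their effect on homotopy groups.

Let $O$ be a finite $\Gamma$-set. The functor $M\mapsto(M^{\sma_HO})_{h\Gamma}$
on $H$-modules commutes with base change. Applying it to $s$ therefore gives a
comodule map
\[
H_*\bigl((Y^{\sma O})_{h\Gamma}\bigr)\to H_*\bigl((C^{\sma O})_{h\Gamma}\bigr)
\]
that is a section of the map induced by $C\to Y$. Its dual is
$H^*(B\Gamma)$-linear, since it comes from a $\Gamma$-equivariant map of
$H$-modules.

Now use Proposition~\ref{prop:sectors} for $C_0\to Y_0$, together with the maps
$\Sym^iF_NC_0\to X_i$. We obtain for each $i$ a section of
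\[
H_*\bigl((\Phi^LX_i)_{hW}\bigr)\to H_*\bigl((\Phi^L(X_i/X_{i-1}))_{hW}\bigr)
\]
whose dual is linear over $\aA$ and $H^*(BW)$. The long exact sequences of the
filtration thus split, and the sections for $i>j$ identify
$H_*((\Phi^L(X/X_j))_{hW})$ with the sum of the homology groups of the
filtration quotients. This sum is of finite type, so dualizing gives the result.
\end{proof}

\section{Reduction of Theorem~\ref{main:segal}}
\label{sec:segal}

Here we deduce Theorem~\ref{main:segal} from an algebraic lemma whose proof is
postponed to Section~\ref{sec:singer}. Let $P=H^*(BC_p)$, let $x\in P^2$ be the
first Chern class of a faithful character $\lambda$, and let $\hat P=P[x^{-1}]$.
For a $P$-module $M$ with a compatible $\aA$-action, $M[x^{-1}]=\hat P\otimes_PM$
is an $\aA$-module by the Cartan formula.

\begin{lem}\label{lem:vanishing}
Let $\Gamma\to C_p$ be a homomorphism of finite groups, $O$ a finite
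$\Gamma$-set, and $Y$ a finite $1$-connective spectrum. Then
\[
\Tor^{\aA}_{s,t}\bigl(\bF,\Sigma H^*_\Gamma(Y^{\sma O})[x^{-1}]\bigr)=0
\qquad\text{for }t-s<|O|/p.
\]
\end{lem}

We also need the inverse limit Adams spectral sequence of Caruso, May, and
Priddy \cite{CMP}, in the form given in \cite[Proposition~2.2]{LNR}. If
$\{Z_m\}$ is a tower of bounded below spectra with mod $p$ homology of finite
type, there is a strongly convergent spectral sequence
\begin{equation}\label{eq:cmp}
\Ext^{s,t}_{\aA}\bigl(\colim_mH^*Z_m,\bF\bigr)\Longrightarrow
\pi_{t-s}\bigl(\holim_mZ_m\bigr)^\wedge_p.
\end{equation}
These $\Ext$ groups are dual to the corresponding $\Tor$ groups.

\begin{prop}\label{prop:tate}
Let $K$ be a normal subgroup of $G$ with $G/K=C_p$, and let $\bar X=X/X_j$ in
the notation of Construction~\ref{cons:filtration}. Then the $p$-completion of
$(\bar X^K)^{tC_p}$ is $(j+1)/(p|G|)$-connective.
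\end{prop}

\begin{proof}
By \cite[16.1]{GM} and the Adams isomorphism,
\[
(\bar X^K)^{tC_p}\simeq\holim_m\Sigma(S^{-m\lambda}\sma\bar X^K)_{hC_p}
\simeq\holim_m\Sigma\bigl(E(G/K)_+\sma S^{-m\lambda}\sma\bar X\bigr)^G.
\]
The $G$-space $E(G/K)$ is universal for the family of subgroups of $K$. Filter
it by adjoining one conjugacy class of subgroups $L\leq K$ at a time. This gives
a finite filtration of the tower, whose quotients are the towers
\[
Z_m=\Sigma\bigl(S^{-m\lambda}\sma\Phi^L\bar X\bigr)_{hW},\qquad W=N_GL/L,
\]
where $W$ acts on $\lambda$ through $W\to G/K$; see \cite[Chapter~V]{LMS}. Each
$Z_m$ is bounded below and of finite type, and the Thom isomorphism gives
\[
\colim_mH^*Z_m\cong\Sigma H^*_W(\Phi^L\bar X)[x^{-1}].
\]
By Proposition~\ref{prop:split}, this is a direct sum of modules to which
Lemma~\ref{lem:vanishing} applies, and by \eqref{eq:orbits} each of them has
$|O|\geq(j+1)/|G|$. The $E_2$-term of \eqref{eq:cmp} therefore vanishes for
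$t-s<(j+1)/(p|G|)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:segal} from Lemma~\ref{lem:vanishing}]
We show that $X=\epsilon^*R$ is $G$-complete by induction on $|G|$, the trivial
group being clear. Choose a normal subgroup $K$ of index $p$. Fix $j$, and put
$\bar X=X/X_j$ and $c=(j+1)/(p|G|)$.

By Lemma~\ref{lem:layers}, $X_j$ is both $G$-complete and $K$-complete. By
induction $X$ is $K$-complete, and hence so is $\bar X$. It follows that
\[
(\bar X^K)^{hC_p}\to(\bar X^{hK})^{hC_p}=\bar X^{hG}
\]
is a $p$-adic equivalence. All geometric fixed point spectra of $\bar X$ are
$c$-connective, so $\bar X^G$ and $\bar X^K$ are $c$-connective. The norm
cofiber sequence
\[
(\bar X^K)_{hC_p}\to(\bar X^K)^{hC_p}\to(\bar X^K)^{tC_p}
\]
and Proposition~\ref{prop:tate} now show that $(\bar X^{hG})^\wedge_p$ is
$c$-connective.

Since $X_j$ is $G$-complete, the fibers of $X^G\to X^{hG}$ and
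$\bar X^G\to\bar X^{hG}$ have the same $p$-completion. We have just seen that it
is $(c-1)$-connective. As $j$ is arbitrary, it is trivial. This proves the first
assertion.

Applying this to all subgroups of $G$, we see that $X\to F(EG_+,X)$ is a mod $p$
equivalence of genuine $G$-spectra. It remains one on geometric fixed points,
and \eqref{eq:tds} gives the second assertion.
\end{proof}

The map in the corollary is the composite
\[
R^{\tau G}\to(R^{\tau G})^\wedge_p\simeq
\Bigl(R\otimes\coprod_{(K)}BW_GK\Bigr)^\wedge_p\to R^\wedge_p,
\]
in which the last arrow is induced by the projection to a point.

\section{The Singer construction and proof of Lemma~\ref{lem:vanishing}}
\label{sec:singer}

It remains to prove Lemma~\ref{lem:vanishing}. We do this by comparing
localization at $x$ with Lannes' fixed point functor. The comparison,
Proposition~\ref{prop:fix} below, is in the spirit of \cite{AGM} and of Lannes
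and Zarati \cite{LZ}; we include a proof of the version that we need.

We use the following facts from \cite{Lannes,Schwartz}. The functor $T$, left
adjoint to $P\otimes-$ on unstable $\aA$-modules, is exact and commutes with
sums, suspensions, and tensor products. The functor $\Fix$, left adjoint to
$P\otimes-$ regarded as a functor to unstable $P$-$\aA$-modules, is exact
\cite[4.6.1.1]{Lannes}, and $\Fix(P\otimes M)=TM$. For a finite group $\Gamma$
and a finite based $\Gamma$-CW complex $Z$, Lannes' theorem (see \cite{HLS})
gives
\begin{equation}\label{eq:lannes}
TH^*_\Gamma(Z)\cong\prod_{[\tau\colon C_p\to\Gamma]}H^*_{C(\tau)}(Z^\tau),
\end{equation}
where the product is over conjugacy classes and $C(\tau)$ is the centralizer.

A map of $\aA$-modules is a \emph{Tor-equivalence} if it induces an isomorphism
on $\Tor^{\aA}_*(\bF,-)$. Let $\Res\colon\Sigma\hat P\to\bF$ be the residue, the
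$\aA$-linear map that is nonzero on $\hat P^{-1}$. Call an unstable module
\emph{even} if it is concentrated in even degrees. For $m$ of degree $2d$ in an
even unstable module $M$, put
\[
\St(m)=\sum_i(-x^{p-1})^{d-i}\otimes\mathcal{P}^im\in P\otimes M,
\]
with $\mathcal{P}^i=Sq^{2i}$ when $p=2$. This operation is additive and
multiplicative. The submodule $\Sigma\hat P\cdot\St(M)$ of
$\Sigma\hat P\otimes M$ is the Singer construction on $M$, and the theorem of
Adams, Gunawardena, and Miller \cite[Theorem~1.3]{AGM} (see also
\cite[\S3]{LNR}) says that
\begin{equation}\label{eq:singer}
\Res\otimes1\colon\Sigma\hat P\cdot\St(M)\to M\quad\text{is a Tor-equivalence.}
\end{equation}

\begin{defn}
Let $\aE$ be the class of unstable modules that have a finite filtration whose
quotients are iterated suspensions of even unstable modules.
\end{defn}

The class $\aE$ is closed under submodules, quotients, tensor products, and
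extensions of unstable modules.

\begin{lem}\label{lem:classE}
If $\Gamma$ is a finite group and $Z$ is a finite based $\Gamma$-CW complex,
then $H^*_\Gamma(Z)\in\aE$. In particular, $P\in\aE$.
\end{lem}

\begin{proof}
The cohomology of $BS^1$ is even. By the Gysin sequence, the cohomology of a
finite cyclic group is either $\bF$ or an extension of $\Sigma H^*(BS^1)$ by
$H^*(BS^1)$. So $H^*(BL)\in\aE$ for every closed subgroup $L$ of a torus
$\bT^k$. Induction over cells shows that the Borel cohomology of any finite
$\bT^k$-CW complex lies in $\aE$.

Embed a finite group $\Pi$ in $U(k)$. By the splitting principle, $H^*(B\Pi)$
injects into the $\Pi$-equivariant cohomology of $U(k)/\bT^k$. This is the
$\bT^k$-equivariant cohomology of the compact manifold $\Pi\backslash U(k)$,
which admits a finite $\bT^k$-CW structure. Thus $H^*(B\Pi)\in\aE$, and
induction over the cells of $Z$ completes the proof.
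\end{proof}

For an unstable $P$-$\aA$-module $M$, the unit $M\to P\otimes\Fix M$ and the
residue define a natural map
\[
\theta_M\colon\Sigma M[x^{-1}]\to\Sigma\hat P\otimes\Fix M\to\Fix M.
\]

\begin{prop}\label{prop:fix}
If the underlying unstable module of $M$ lies in $\aE$, then $\theta_M$ is a
Tor-equivalence.
\end{prop}

\begin{proof}
Let $\Delta_s(M)$ be the $s$th homology group of the cone of
$\bF\otimes^{\mathbb{L}}_{\aA}\theta_M$. We must show that $\Delta_*(M)=0$. The
source and target of $\theta$ are exact functors that preserve sums. So
$\Delta_*$ preserves sums and takes short exact sequences to long exact
sequences, and $\Delta_s=0$ for $s<0$.

\emph{Step 1: $M=P\otimes F$, with $F$ the free even unstable module on a class
of degree $2n$.} Let $\Lambda\subset\bF[y]=H^*(BS^1)$ be the span of the
$y^{p^i}$ for $i\geq0$, and write $\TS^n$ for the functor of
$\Sigma_n$-invariant $n$-fold tensors. Then $F\cong\TS^n\Lambda$; compare
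\cite[\S1.6]{Schwartz}. Indeed, $F$ has a basis given by the Milnor operations
$\mathcal{P}(r_1,r_2,\dotsc)$ with $\sum r_i\leq n$, and these carry
$y^{\otimes n}$ to the monomial basis of $\TS^n\Lambda$.

We have $T\Lambda=\Lambda\oplus\bF a$ with $a$ in degree zero, and the unit
$\Lambda\to P\otimes T\Lambda$ is
\[
y^{p^i}\mapsto1\otimes y^{p^i}+x^{p^i}\otimes a.
\]
Since $T$ is exact and monoidal, $TF=\TS^n(T\Lambda)$, and the unit for $F$ is
$\TS^n$ of the unit for $\Lambda$.

Let $Q=\bF[x^{\pm1}]\subset\hat P$, and let $e\colon Q\otimes\Lambda\to Q$ be the
$Q$-linear and $\aA$-linear map sending $y^{p^i}$ to $x^{p^i}$. Since
$\St(y^{p^i})=(y^p-x^{p-1}y)^{p^i}$, the kernel of $e$ is $Q\cdot\St(\Lambda)$.
The unit thus gives a map of short exact sequences
\[
\begin{array}{ccccc}
Q\cdot\St(\Lambda)&\longrightarrow&Q\otimes\Lambda&\overset{e}{\longrightarrow}&Q\\
\downarrow&&\downarrow&&\downarrow\\
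Q\otimes\Lambda&\longrightarrow&Q\otimes T\Lambda&\longrightarrow&Qa
\end{array}
\]
that is the inclusion on the left and an isomorphism on the right. Both rows
split as $Q$-modules. Apply $\TS^n$ over $Q$ to the middle column, and filter by
the number $m$ of tensor factors that lie in the left column. Because $\St$ is
multiplicative, the map on the $m$th filtration quotient is the inclusion
\[
Q\cdot\St(\TS^m\Lambda)\to Q\otimes\TS^m\Lambda.
\]
The filtration on the target is induced from one on $TF$, so it is respected by
the residue after extending scalars to $\hat P$. Hence $\theta_M$ is a map of
finitely filtered modules whose associated graded is the sum of the maps
\eqref{eq:singer} for $\TS^m\Lambda$, $0\leq m\leq n$. It is therefore a
Tor-equivalence.

\emph{Step 2: $M=P\otimes E$, with $E\in\aE$.} Suppose first that $E$ is even.
Choose a surjection onto $E$ from a sum of free even unstable modules, with
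kernel $E'$. Then $E'$ is even, and Step~1 gives
$\Delta_s(P\otimes E)\cong\Delta_{s-1}(P\otimes E')$. By induction on $s$, these
groups vanish for all even $E$. The case of general $E\in\aE$ follows by
suspensions and extensions.

\emph{Step 3: the general case.} Let $M'$ be the kernel of the action map
$P\otimes M\to M$. It lies in $\aE$ because $P\otimes M$ does. Step~2 gives
$\Delta_s(M)\cong\Delta_{s-1}(M')$, and we conclude by induction on $s$ again.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:vanishing}]
Suppose first that $Y$ is a finite wedge of spheres of positive dimension,
regarded as a space, and put $M=H^*_\Gamma(Y^{\sma O})$. By
Lemma~\ref{lem:classE} and Proposition~\ref{prop:fix}, it suffices to show that
$\Fix M$ vanishes in degrees less than $|O|/p$, since then
$\Tor^{\aA}_{s,t}(\bF,\Fix M)=0$ for $t-s<|O|/p$. The surjection
$P\otimes M\to M$ makes $\Fix M$ a quotient of $TM$. For
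$\tau\colon C_p\to\Gamma$, the fixed point space $(Y^{\sma O})^\tau$ is
$Y^{\sma(O/\tau)}$, and $|O/\tau|\geq|O|/p$. The required vanishing now follows
from \eqref{eq:lannes}.

In general, localize $Y$ at $p$ and choose a cell structure with one cell for
each element of a basis of $H_*Y$. The skeleta filter $Y$, with associated
graded a $p$-local wedge $Y'$ of spheres of positive dimension. They induce a
finite $\Gamma$-equivariant filtration of $Y^{\sma O}$ with associated graded
$(Y')^{\sma O}$. The filtration of $H\sma Y$ splits as a filtration of
$H$-modules, and hence so does that of $H\sma(Y^{\sma O})_{h\Gamma}$. It follows
that $H^*_\Gamma(Y^{\sma O})$ has a finite filtration by $P$-$\aA$-submodules
whose quotients are direct summands of $H^*_\Gamma((Y')^{\sma O})$. Localization
is exact, and the stated vanishing passes to summands and extensions.
\end{proof}

\end{document}
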